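\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\title{Finite time blow-up and sharpness of the Laplacian dissipation for the two-dimensional generalized Navier-Stokes-Maxwell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

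\begin{document}
\maketitle

\begin{abstract}
We prove that smooth solutions of the unforced incompressible Navier-Stokes-Maxwell equations with Ohm's law in $\R^2$ can blow up in finite time when the viscous term is $(-\Delta)^\alpha v$ with $\frac12<\alpha<1$. All smooth solutions are global when $\alpha=1$, so the Laplacian is the sharp order of dissipation in the plane. The result holds for every viscosity, conductivity and speed of light. The data are smooth and compactly supported, the electromagnetic field is arbitrarily small in $L^2\cap L^\infty$, and the fluid speed exceeds the speed of light by an arbitrarily small amount. The velocity becomes unbounded at an explicit rate along a light ray, while it remains bounded in $L^p$ for every $p\in[2,\infty)$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The system}

We study the generalized Navier-Stokes-Maxwell equations
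\begin{equation}\label{NSM}\tag{NSM}
\left\{
\begin{aligned}
\partial_t v+v\cdot\nabla v+\nabla\pi&=-\nu(-\Delta)^\alpha v+j\times B,\\
\tfrac1c\partial_tE-\nabla\times B&=-j,\\
\tfrac1c\partial_tB+\nabla\times E&=0,\\
\sigma(cE+v\times B)&=j,\\
\dv v=\dv B&=0.
\end{aligned}
\right.
\end{equation}
The velocity $v$, the electric field $E$, the magnetic field $B$ and the current $j$ depend on $x\in\R^2$ and take values in $\R^3$, as in \cite{Ma,KLN}. The viscosity $\nu$, the conductivity $\sigma$ and the speed of light $c$ are positive. With $\Lambda=(-\Delta)^{1/2}$, smooth solutions satisfy
\begin{equation}\label{energy}
\frac12\frac{d}{dt}\|(v,E,B)\|_{L^2}^2+\nu\|\Lambda^\alpha v\|_{L^2}^2+\frac1\sigma\|j\|_{L^2}^2=0 .
\end{equation}
Admissible data in $C_c^\infty$ generate a unique maximal solution, which belongs to $C([0,T_*);H^s)$ for every $s$. If $T_*<\infty$, its $H^3$ norm is unbounded. This follows from the usual energy method; see \cite[Theorem 1.4]{KLN}, whose proof is unaffected by a dissipative term.

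\subsection{The state of the art}

\textbf{A. Global regularity.} For $\alpha=1$, Masmoudi \cite{Ma} proved that $T_*=\infty$ for data of any size. Ars\'enio and Gallagher \cite{AG} obtained bounds uniform in $c$, and Kang, Lee and Nguyen \cite{KLN} enlarged the admissible range of Sobolev exponents. For small data and decay, see \cite{GIM,HIS}. A logarithmically weaker dissipation is also sufficient, by a result of Wen and Ye described in \cite[Remark 1.2]{KLN}. In the same remark, Kang, Lee and Nguyen propose $\alpha=\frac d2$ as the critical exponent in dimension $d$ on the basis of a scaling heuristic, and point to the planar case $\alpha<1$ as a difficult problem.

The neighbouring planar models have no such threshold. The fluid equation alone is globally regular for every $\alpha\geq0$. So is the planar resistive MHD system, which corresponds to $c=\infty$, for $\alpha\geq\frac12$ \cite{TYZ}. For $\nu=0$, Ars\'enio and Houamed \cite{AH} constructed global solutions with a solenoidal Ohm's law and a normal structure, when $c$ is large compared with the data.

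\medskip\noindent
\textbf{B. Instability.} For $\nu=0$, Houamed proved ill-posedness in the Yudovich class \cite{H1} and norm inflation for the vorticity \cite{H2}. For the linear Maxwell-Ohm system with a \emph{prescribed} velocity, Yu \cite{Yu} showed that a fast flow amplifies a wave packet travelling with it, and deduced a loss of weak stability. These results do not give a singularity of the coupled system, and we know of none in the literature on the planar equations \eqref{NSM}.

\subsection{Main result}

We show that the exponent $\alpha=1$ cannot be lowered.

\begin{theorem}[Blow-up below the Laplacian]\label{main}
Let $\frac12<\alpha<1$ and $c,\nu,\sigma,\epsilon>0$. There are divergence-free fields $v_0,E_0,B_0\in C_c^\infty(\R^2;\R^3)$ with
\[
\|v_0\|_{L^\infty}\le(1+\epsilon)c,\qquad \|\nabla v_0\|_{L^\infty}+\|(E_0,B_0)\|_{L^2\cap L^\infty}\le\epsilon,
\]
for which the smooth solution of \eqref{NSM} has a finite lifespan $T_*$. It has the following properties.
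\begin{enumerate}
\item[(i)] \textnormal{(Rate).} There is $C>0$ such that, for $t$ close to $T_*$,
\[
\frac1C\,\frac{|\log(T_*-t)|^5}{T_*-t}\le\|v(t)\|_{L^\infty}\le C\,\frac{|\log(T_*-t)|^5}{T_*-t}.
\]
\item[(ii)] \textnormal{(Location).} For every $\theta>0$, we have $|v(t,x)|\le C_\theta(1+|x-cte_1|^{-\theta})$ on $[0,T_*)\times\R^2$. In particular, $v\in L^\infty(0,T_*;L^p)$ for all $p\in[2,\infty)$.
\end{enumerate}
\end{theorem}

\begin{remark} The following points explain the proof and the scope of the theorem.
\begin{enumerate}
\item Strategy of proof. Take $c=\sigma=1$, move with the speed of light in the direction $e_1$, and put $u=v-e_1$. A high frequency wave with magnetic polarization $b\perp e_1$ and energy density $\rho$ is then at rest. To leading order,
\begin{equation}\label{reduced}
\partial_t\rho=u_1\rho,\qquad j\times B=-\rho\,(I-b\otimes b)u .
\end{equation}
Thus a tiny packet grows where $u_1>0$, until it becomes an obstacle that lets the fluid pass only in the direction $b$. A suitable finite family of such obstacles, of rapidly decreasing sizes, multiplies the velocity near its centre by a factor $A>1$. The data contain infinitely many of these families, which switch on one after another in geometrically decreasing times.

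Two features keep the errors under control. Each packet lies ahead of all larger ones, so finite speed of propagation keeps their errors out of the fastest part of the flow. Also, the packets that are still dormant sit at the maximum of $u_1$, so their errors grow essentially no faster than they do.

\item Origin of the ideas. The first law in \eqref{reduced} is classical geometric optics \cite{Lax}, and it is the amplification used in \cite{Yu}. Building a singularity from infinitely many scales, each amplifying the next, is an idea of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CM,CMZ}. It also underlies the recent constructions for the Euler and ideal MHD equations \cite{OAI,ABC,DY}. Our families of obstacles are in the spirit of De Giorgi's unbounded solutions of elliptic systems \cite{DG}. We use a profile whose potential is constant on its support, an Eshelby-type property \cite{Es,FM}. Appendix D uses Alinhac's ghost weight \cite{Al}.

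\item By (ii), no Ladyzhenskaya-Prodi-Serrin condition $v\in L^s_tL^p_x$ with $2\le p<\infty$ implies regularity for \eqref{NSM} in this range of $\alpha$.

\item We do not settle the range $0\le\alpha\le\frac12$. At speed $V$ and scale $h$ the Reynolds number is $Vh^{2\alpha-1}$, and our proof needs it to be small. The proof also uses the third components of the fields.
\end{enumerate}
\end{remark}

Section \ref{s2} constructs the data and deduces Theorem \ref{main} from two propositions, which are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} contains the linear tools.

\section{Proof of Theorem \ref{main}}\label{s2}

\textbf{Step 1: Normalization and notation.} Replacing $(t,x)$ by $(\sigma c^2t,\sigma cx)$ and dividing $(v,E,B)$ by $c$, we may assume $c=\sigma=1$, with a different $\nu$. We then use $x-te_1$ as the space variable and set $u=v-e_1$, $F=(E,B)$. The system becomes
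\begin{equation}\label{moving}
\partial_tu+u\cdot\nabla u+\nabla\pi+\nu\Lambda^{2\alpha}u=j\times B,\qquad \cL F=0,\qquad j=E+(e_1+u)\times B,
\end{equation}
where
\begin{gather*}
\cL F=\partial_tF+\mathsf A_1\partial_1F+\mathsf A_2\partial_2F+(E+(e_1+u)\times B,0),\\
\mathsf A_1F=(-E-e_1\times B,\,-B+e_1\times E),\qquad \mathsf A_2F=(-e_2\times B,\,e_2\times E).
\end{gather*}
Both matrices are symmetric, and $\ker\mathsf A_1=\{(g,e_1\times g):g\perp e_1\}$.

Let $\mathbb P$ be the Leray projection and let $K_t$ be the kernel of $e^{-\nu t\Lambda^{2\alpha}}\mathbb P$. Put
\[
\cS f(t)=\int_0^\infty K_s*f(t-s)\,ds,\qquad \cG f=\int_0^\infty K_s*f\,ds=\nu^{-1}\Lambda^{-2\alpha}\mathbb Pf .
\]
Forces are extended by zero to negative times. We fix $p\in(\frac1\alpha,2)$, $q<\infty$ and $\eta>0$ with $\eta+\max\{\frac2p,1+\frac2q\}<2\alpha$. The H\"older seminorm for the distance $|x-x'|+|t-t'|^{1/2\alpha}$ is denoted by $[\,\cdot\,]_\eta$, and $\|f\|_{C^\eta}=\|f\|_{L^\infty}+[f]_\eta$. The closed unit disk is $\D$.

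\medskip\noindent
\textbf{Step 2: An amplifying family of obstacles.} Let
\[
\varrho(y)=\nu\,4^\alpha\,\Gamma(1-\alpha)^{-2}(1-|y|^2)_+^{-\alpha},
\]
and define the matrix $D(y)$ by $D(y)U=\cG(\varrho U)(y)$ for $U\in\R^3$. By Appendix C, $D$ is bounded, smooth outside $\D$, and equal to $D_0=\operatorname{diag}(\frac12,\frac12,1)$ on $\D$.

For a unit vector $g\perp e_1$, put $b=e_1\times g$ and $M=I-b\otimes b=e_1\otimes e_1+g\otimes g$. The steady flow past the obstacle $m\varrho$, that is, the solution of $u+\cG(m\varrho Mu)=U$, is $u=\cT_g(m,y)U$, where
\begin{equation}\label{transfer}
\begin{aligned}
\cT_g(m,y)&=I-mD(y)M(I+mD_0M)^{-1}\\
&=I-D(y)\Big(\frac{2m}{2+m}\,e_1\otimes e_1+\frac{m}{1+m\,g\cdot D_0g}\,g\otimes g\Big).
\end{aligned}
\end{equation}
This matrix is bounded. Uniformly in $y$,
\begin{equation}\label{Tbounds}
|\cT_g(m,y)-I|\le Cm,\qquad |\cT_g(m,y)-\cT_g(\infty,y)|\le C(1+m)^{-1}.
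\end{equation}

\begin{lemma}\label{cycle}
There are an integer $J\ge3$, unit vectors $g_i\perp e_1$ and points $Y_i\in\R^2$ with $Y_{i,1}>1$, for $0\le i<J$, with the following properties. Here $\cT_i=\cT_{g_i}(\infty,Y_i)$ and $\cB=\cT_{J-1}\cdots\cT_0$.
\begin{enumerate}
\item[(a)] The matrix $\cB$ has a simple eigenvalue $A>1$, with an eigenvector $\bar U$ such that $\bar U_1=1$. Its other eigenvalues have modulus less than $A$.
\item[(b)] For $i\le J-2$, we have $(\cT_{g_i}(m,Y_i)U)_1=\kappa_i(m)U_1$, where $\inf_{m\ge0}\kappa_i(m)>0$.
\item[(c)] For all $i$ and all $y\in\R^2$, we have $(\cT_{g_i}(\infty,y)\cT_{i-1}\cdots\cT_0\bar U)_1\le A$.
\end{enumerate}
\end{lemma}

The proof is in Appendix C. We extend $g_i$ and $Y_i$ periodically to all indices $n$, and write $b_n,M_n$ for the corresponding $b,M$.

\medskip\noindent
\textbf{Step 3: The initial data.} Fix $\varepsilon_0\in(0,1)$ with $\varepsilon_0|\bar U|\le\epsilon$, and let $k_0$ be a large integer. Positive constants $C$ and $\gamma$ may change from line to line, but never depend on $k_0$, on the indices $n,k$, or on time. We write $X\asymp Y$ for $\gamma Y\le X\le CY$.

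The packets are indexed by $n\ge n_0=Jk_0$. Packet $n$ belongs to \emph{block} $k(n)=\lfloor n/J\rfloor$. Set
\begin{gather*}
h_n=e^{-n^4},\qquad \ell_n=\sqrt{h_nh_{n+1}},\qquad \lambda_n=e^{n^{11/2}},\qquad \delta_n=\lambda_n^{-1/2},\\
V_k=\varepsilon_0A^{k-k_0},\qquad \Theta_k=k^6-(k_0-1)^6,\\
X_n=-\sum_{l\ge n}h_lY_l,\qquad \Omega_n=X_n+h_n\D,\qquad \cR_n=\{\ell_n\le|x|\le\ell_{n-1}\}.
\end{gather*}
Then $5k^5\le\Theta_k-\Theta_{k-1}\le6k^5$ for $k\ge k_0$, and both $h_n/\ell_n$ and $\ell_{n-1}/h_n$ exceed $e^{n^3}$. Since $Y_{n,1}>1$,
\begin{equation}\label{geometry}
\Omega_n\subset\{x_1\le-2\ell_n\}\cap\{|x|\le\tfrac12\ell_{n-1}\}.
\end{equation}
When working with packet $n$, we write $y=(x-X_n)/h_n$.

Take a smooth $\chi:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Define
\begin{gather*}
\varrho_n(y)=\varrho(y)\,\chi^2\big(e^{n^2}(1-|y|)\big),\qquad a_n^0(x)=\big(2e^{-\Theta_{k(n)}}h_n^{-2\alpha}\varrho_n(y)\big)^{1/2},\\
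F_n^0=\lambda_n^{-1}\Big(-\nabla\times\big(a_n^0\sin(\lambda_nx_1)b_n\big),\ \nabla\times\big(a_n^0\sin(\lambda_nx_1)g_n\big)\Big),\qquad (E_0,B_0)=\sum_nF_n^0 .
\end{gather*}
The leading part of $F_n^0$ is $a_n^0\cos(\lambda_nx_1)(g_n,b_n)$. Since $\Theta_{k(n)}\sim(n/J)^6$ as $n\to\infty$, the series converges in every $C^l$. Its sum is divergence-free, supported in $\D$, and bounded by $e^{-k_0^4}$.

For the velocity, write $e_1+\varepsilon_0\bar U=(\bar v_h,\bar v_3)$ and put $L=k_0^{10}$. Choose $x_*$ with $-x_*^\perp=L\bar v_h/|\bar v_h|$, and $\chi_0\in C_c^\infty((0,\infty);[0,1])$ with $\chi_0(1)=1$. Set
\[
v_0(x)=\chi_0\Big(\frac{|x-x_*|}L\Big)\Big(|\bar v_h|\frac{(x-x_*)^\perp}{|x-x_*|},\ \bar v_3\Big).
\]
These data satisfy the bounds of the theorem when $k_0$ is large. The field $e^{-\nu t\Lambda^{2\alpha}}v_0$ is a circular flow with a radial third component, so its convective term is a gradient. Hence
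\[
u^0(t,x)=(e^{-\nu t\Lambda^{2\alpha}}v_0)(x+te_1)-e_1
\]
solves the first equation of \eqref{moving} without force. It satisfies
\begin{equation}\label{background}
|u^0|\le C,\qquad |\nabla_{t,x}u^0|\le Ck_0^{-10},\qquad u^0(0,0)=\varepsilon_0\bar U .
\end{equation}

\medskip\noindent
\textbf{Step 4: Two propositions.} Let $u$ be a bounded Lipschitz field on $[0,T]\times\R^2$. Let $u^n$ be its mollification in $x$ at scale $\delta_n$, with a kernel supported in $\delta_n\D$. Define
\begin{equation}\label{defs}
a_n=a_n^0\exp\Big(\frac12\int_0^tu^n_1\,ds\Big),\quad \rho_n=\tfrac12a_n^2,\quad w_n=-\cS(\rho_nM_nu),\quad u^\flat=u-\sum_nw_n .
\end{equation}
Since $u$ is bounded, $\sum_n\|\rho_n\|_{L^\infty}$ and $\sum_n\|w_n\|_{L^\infty}$ are finite. The first proposition describes the reduced dynamics \eqref{reduced} and allows an arbitrary small error.

\begin{proposition}[The cascade]\label{cascade}
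Assume $T\le k_0^6$ and $\|u^\flat-u^0\|_{C^\eta}\le k_0^{-4}$ on $[0,T]\times\R^2$. Then there are times $0=t_{k_0}<\dots<t_{k_1}\le T$ and positive $C^1$ functions $m_n(t)$ with the following properties, where $t_k=\infty$ for $k>k_1$.
\begin{enumerate}
\item[(i)] We have $t_{k+1}-t_k\asymp k^5/V_k$ for $k<k_1$, and $T-t_k\le Ck^5/V_k$ for $k\le k_1$. In particular, $T\le Ck_0^5$. Moreover, $\|u(t)\|_{L^\infty}\asymp V_k$ for $t_k\le t<t_{k+1}$.
\item[(ii)] We have $|u|\le CV_{k(n)}$ for $|x|\ge\ell_n$. Consequently, $|u|\le C_\theta(1+|x|^{-\theta})$ for every $\theta>0$.
\item[(iii)] We have $m_n\le n^6$ and $\rho_n=h_n^{-2\alpha}m_n\varrho_n(y)e^{\zeta_n}$, where $|\zeta_n|\le1$ and $\nabla\zeta_n=\int_0^t\nabla u_1^n\,ds$ on $\Omega_n$.
\item[(iv)] For every $n$,
\[
\int_0^T\Big(\sup_{|x|\ge\ell_n}u_1-\frac{\dot m_n}{m_n}\Big)_+dt\le Cn^5.
\]
\end{enumerate}
The time $t_k$ depends only on the restriction of $u$ to $[0,t_k]$.
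\end{proposition}

Now let $(u,F)$ be the solution with the data of Step 3. Put
\begin{gather*}
f^r=j\times B+\sum_n2\rho_n\cos^2(\lambda_nx_1)M_nu,\qquad f^o=-\sum_n\rho_n\cos(2\lambda_nx_1)M_nu,\\
H=u\otimes u-u^0\otimes u^0,\qquad \cN(t)=\|f^r(t)\|_{L^p}+\|(f^o-\dv H)(t)\|_{W^{-1,q}} .
\end{gather*}
By Duhamel's formula, $u^\flat=u^0+\cS(f^r+f^o-\dv H)$. By \eqref{holder}, Proposition \ref{cascade} therefore applies whenever $T\le k_0^6$ and $\cN\le k_0^{-11}$ on $[0,T]$.

\begin{proposition}[Justification of the reduced dynamics]\label{averaging}
Assume $T<T_*$, $T\le k_0^6$ and $\cN\le k_0^{-11}$ on $[0,T]$. Then $\cN\le e^{-k_0}$ on $[0,T]$.
\end{proposition}

\noindent
\textbf{Step 5: Conclusion.} The function $\cN$ is continuous on $[0,T_*)$, and $\cN(0)\le e^{-k_0}$. By Proposition \ref{averaging}, $\cN\le e^{-k_0}$ for all $t<\min\{T_*,k_0^6\}$. Proposition \ref{cascade}(i) then forces $T_*\le Ck_0^5$.

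Suppose that $u$ is bounded on $[0,T_*)\times\R^2$. Then $\sum_n\rho_n$ is bounded by \eqref{defs}, so $j\times B\in L^\infty(0,T_*;L^p)$. This contradicts Lemma \ref{continuation}. Hence all the times $t_k$ occur before $T_*$. For $t_k\le t<t_{k+1}$ we obtain
\[
\|u(t)\|_{L^\infty}\asymp V_k,\qquad T_*-t\asymp k^5/V_k .
\]
As $k\to\infty$ we have $|\log(T_*-t)|\sim k\log A$, which proves (i). Part (ii) follows from Proposition \ref{cascade}(ii) and \eqref{energy}. \qed

\section{Proof of Proposition \ref{cascade}}\label{s3}

The velocity that the larger scales impose on packet $n$ is
\[
U_n(t)=u^\flat(t,0)+\sum_{l<n}w_l(t,0).
\]
Define
\begin{gather*}
\dot m_n=\frac{2m_n}{2+m_n}U_{n,1},\quad m_n(0)=e^{-\Theta_{k(n)}},\qquad \xi_n=\int_0^tU_{n,1}\,ds,\\
\zeta_n=\int_0^tu_1^n\,ds-\log\frac{m_n}{m_n(0)},\qquad I_n=\int_0^t\frac{m_n|U_n|}{(1+m_n)^2}\,ds .
\end{gather*}
Then $\rho_n=h_n^{-2\alpha}m_n\varrho_ne^{\zeta_n}$, and
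\begin{equation}\label{mxi}
\log m_n+\tfrac12m_n=\xi_n-\Theta_{k(n)}+\tfrac12m_n(0).
\end{equation}

\medskip\noindent
\textbf{Step 1: Bootstrap assumption.} Assume that on $[0,T']$, for all $n$,
\begin{equation}\label{boot}
m_n\le n^6,\qquad I_n\le n,\qquad \sup_{\Omega_n}|\zeta_n|\le1,\qquad \sup_{\Omega_n}|u|\le A^n .
\end{equation}
These inequalities are strict at $t=0$. As $n\to\infty$, both $U_n$ and $u^n|_{\Omega_n}$ converge to $u(t,0)$, and $m_n\to0$, uniformly on $[0,T]$. So all but finitely many of the inequalities are strict on the whole of $[0,T]$. It therefore suffices to prove that they are all strict on $[0,T']$; we may then take $T'=T$.

\medskip\noindent
\textbf{Step 2: Separation of scales.} By \eqref{boot}, $h_n^{2\alpha}\rho_n\le e^{2n^2}$. Rescale $x$ by $h_n$ and $t$ by $h_n^{2\alpha}$. Then \eqref{unit} gives
\begin{equation}\label{wn}
|w_n|\le e^{Cn^2}(1+|y|)^{2\alpha-2},\qquad [w_n]_\eta\le e^{Cn^2}h_n^{-\eta}.
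\end{equation}
The first bound shows that $\sum_{l>n}|w_l|\le e^{-\gamma n^3}$ for $|x|\ge\ell_n$, and that $|u|\le C$ for $|x|\ge\ell_{n_0-1}$. The second shows that $u^\flat+\sum_{l<n}w_l$ varies by at most $e^{-\gamma n^3}$ over parabolic distances $\ell_{n-1}$. Hence
\begin{gather}
u=U_n+w_n+O(e^{-\gamma n^3})\quad\text{on }\cR_n,\label{local}\\
|U_n(t)-U_n(t')|\le e^{-\gamma n^3}\quad\text{if }|t-t'|\le\ell_{n-1}^{2\alpha}.\label{slow}
\end{gather}
From \eqref{geometry}, \eqref{wn} and \eqref{local} we also get
\begin{equation}\label{moll}
|u^n-u|\le e^{-\gamma n^3}\quad\text{on }\Omega_n .
\end{equation}

\medskip\noindent
\textbf{Step 3: The response is quasi-static.} Work in the rescaled variables, and put $\cM=h_n^{2\alpha}\rho_nM_n$. For $t<0$ set $\cM=0$ and $u(t)=u(0)$. On $\D$ we have
\[
u+\cS(\cM u)=f,\qquad f:=u-w_n .
\]
Let $\Delta_\tau\phi=\phi(t)-\phi(t-\tau)$, where $0\le\tau\le(\ell_{n-1}/h_n)^{2\alpha}$. By \eqref{local} and \eqref{slow}, $|\Delta_\tau f|\le e^{-\gamma n^3}$. Also $|\Delta_\tau\cM|\le e^{-\gamma n^3}$. Indeed, in the original time variable $|\partial_t\rho_n|\le2A^n\rho_n$, and the jump of $\cM$ at $t=0$ is at most $e^{-\gamma n^5}$. Now
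\[
\Delta_\tau u+\cS(\cM\Delta_\tau u)=\Delta_\tau f-\cS\big((\Delta_\tau\cM)\,u(\cdot-\tau)\big).
\]
Lemma \ref{brinkman}, with $\mu=e^{2n^2}$, gives $|\Delta_\tau u|\le e^{-\gamma n^3}$ on $\D$. By \eqref{quasi},
\begin{equation}\label{static}
w_n=-m_n\cG(\varrho_ne^{\zeta_n}M_nu)+O(e^{-\gamma n^3})\quad\text{on }\R^2,
\end{equation}
where $\cG$ acts in the variable $y$. Together with \eqref{local}, \eqref{boot} and \eqref{interp}, this yields $|U_n|\le e^{Cn}$.

\medskip\noindent
\textbf{Step 4: Each packet keeps its shape.} We return to the original time variable and drop the index $n$ from $m,U,M,\zeta$. Let $\|\cdot\|$ be the norm of $L^2(\varrho_n\,dy)$. Set
\[
\bar u=(I+mD_0M)^{-1}U,\qquad \phi=e^\zeta Mu-M\bar u .
\]
Then $\bar u_1=\dot m/m$ and $|M\bar u|\le C|U|/(1+m)$. By \eqref{interp}, $|\cG((\varrho-\varrho_n)M\bar u)|\le e^{-\gamma n^2}$. So \eqref{static} becomes
\begin{equation}\label{expand}
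U+w_n=\cT_{g_n}(m,y)U-m\cG(\varrho_n\phi)+O(e^{-\gamma n^2})\quad\text{on }\R^2 .
\end{equation}
On $\D$ we therefore have the two identities
\begin{equation}\label{two}
u-\bar u+m\cG(\varrho_n\phi)=O(e^{-\gamma n^2}),\qquad M(u-\bar u)=e^{-\zeta}\phi+(e^{-\zeta}-1)M\bar u .
\end{equation}
Test the first with $\varrho_n\phi$. Using $\cG\ge0$, $M\phi=\phi$ and the second identity, we find
\begin{equation}\label{phi}
\|\phi\|\le C|M\bar u|\,\|\zeta\|+e^{-\gamma n^2}.
\end{equation}
We estimate $u_1-\bar u_1$ from the first identity in \eqref{two} if $m\le1$, and from the second if $m\ge1$. Since $\partial_t\zeta=u_1^n-\bar u_1$, \eqref{moll} and \eqref{phi} give
\[
\|\partial_t\zeta\|\le C\frac{m|U|}{(1+m)^2}\|\zeta\|+e^{-\gamma n^2}.
\]
We have $\zeta(0)=0$, $I_n\le n$ and $T\le n^6$. Gronwall's inequality and \eqref{phi} yield $\|\zeta\|+\|\phi\|\le e^{-\gamma n^2}$. Since $|\phi|\le e^{Cn}$, \eqref{interp} gives $|\cG(\varrho_n\phi)|\le e^{-\gamma n^2}$ everywhere.

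Consequently $|\partial_t\zeta_n|+|\zeta_n|\le e^{-\gamma n^2}$ on $\Omega_n$, which improves the third bound in \eqref{boot}. The origin $x=0$ corresponds to $y=Y_n+O(e^{-n^3})$. So \eqref{local} and \eqref{expand} give
\begin{align}
u&=\cT_{g_n}(m_n,y)U_n+O(e^{-\gamma n^2})\quad\text{on }\cR_n,\label{profile}\\
U_{n+1}&=\cT_{g_n}(m_n,Y_n)U_n+O(e^{-\gamma n^2}).\label{rec}
\end{align}
Moreover, $U_{n_0}=\varepsilon_0\bar U+O(k_0^{-4})$ by the hypothesis and \eqref{background}.

\medskip\noindent
\textbf{Step 5: Solving the recursion.} Give the $\cB$-invariant plane complementary to $\bar U$ a norm $|\cdot|_*$ for which $A^{-1}\cB$ is a strict contraction. Write
\[
U_{Jk}=V_k(\beta_k\bar U+Z_k),
\]
with $Z_k$ in this plane, and put $\beta_{k_0-1}=1$.

Let $t_{k_0}=0$. Let $t_k'$ and $t_{k+1}$ be the first times at which $\xi_{Jk}$ equals $\Theta_k$ and $\Theta_k+k^3$, respectively. A time that is not reached in $[0,T']$ is set equal to $\infty$. We prove by induction on $k$ that
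\begin{gather}
\xi_{Jk}\le\Theta_{k-1}+k^4\ \text{ for }t\le t_k,\qquad \xi_{Jk}(t_k)\ge\Theta_{k-1}-k^4\ \text{ if }t_k<\infty,\label{inda}\\
|Z_k|_*\le k^{-2}\quad\text{and}\quad|\beta_k-\beta_{k-1}|\le k^{-2}\quad\text{for }t\ge t_k.\label{indb}
\end{gather}
Both statements hold for $k=k_0$. Assume them up to $k$. Then $t_k\le t_k'\le t_{k+1}$, and $|\beta_k-1|\le2/k_0$ for $t\ge t_k$. By \eqref{rec} and Lemma \ref{cycle}(b), every $n$ in block $k$ satisfies
\begin{equation}\label{block}
U_{n,1}\asymp V_k,\qquad |U_n|+|U_{n+1}|\le CV_k\qquad\text{for }t\ge t_k .
\end{equation}

We claim that
\begin{equation}\label{clocks}
|\xi_n-\xi_{Jk}|\le C\qquad\text{for }t\le t_k'\text{ and }Jk\le n\le J(k+1).
\end{equation}
Suppose this holds for some $n$ in block $k$. Then $m_n\le C\exp(\xi_{Jk}-\Theta_k)$ for $t\le t_k'$, by \eqref{mxi}. In particular,
\begin{equation}\label{dormant}
m_n\le e^{-k^5}\qquad\text{for }t\le t_k .
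\end{equation}
We use $|U_n|\le e^{Cn}$ before $t_k$, and $|U_n|\le C\dot\xi_{Jk}$ after $t_k$. This gives $\int_0^tm_n|U_n|\,ds\le C$ for $t\le t_k'$. By \eqref{rec} and \eqref{Tbounds}, the claim passes from $n$ to $n+1$, which proves \eqref{clocks}.

For $n$ in block $k$, \eqref{mxi}, \eqref{block} and \eqref{clocks} now give
\begin{equation}\label{saturate}
m_n\asymp1+V_k(t-t_k')\qquad\text{for }t\ge t_k'.
\end{equation}
Also $V_k(t-t_k')\le Ck^3$ for $t\le t_{k+1}$, and $V_k(t_{k+1}-t_k')\asymp k^3$ if $t_{k+1}$ is finite. Therefore $|\xi_{J(k+1)}-\xi_{Jk}|\le Ck^3$ for $t\le t_{k+1}$, which proves \eqref{inda} for $k+1$. For $t\ge t_{k+1}$ we have $m_n\ge\gamma k^3$ throughout block $k$. Hence
\[
U_{J(k+1)}=\cB U_{Jk}+O(V_kk^{-3}).
\]
Since $A^{-1}\cB$ contracts $Z_k$, this proves \eqref{indb} for $k+1$.

\medskip\noindent
\textbf{Step 6: Closing the bootstrap and proof of (i)--(iii).} The vectors $U_n$ are bounded uniformly in $n$, because $\sum\|w_l\|_{L^\infty}<\infty$. By \eqref{block}, only finitely many $t_k$ are finite. By \eqref{inda} and \eqref{block}, $t_{k+1}-t_k\asymp k^5/V_k$ when $t_{k+1}$ is finite, and the last interval satisfies the same upper bound. Summing, we get $T'-t_k\le Ck^5/V_k$. Then \eqref{saturate} and the bounds before $t_k'$ give
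\[
m_n\le Cn^5,\qquad I_n\le C\log n .
\]
Let $t_k\le t<t_{k+1}$. By \eqref{block}, \eqref{dormant} and \eqref{rec}, we have $|U_n|\le CV_{\min\{k,k(n)\}}$ for all $n$. By \eqref{profile}, $u$ satisfies the same bound on $\cR_n$. All the inequalities in \eqref{boot} are thus strict, and we may take $T'=T$.

By \eqref{wn} and \eqref{local}, $u=U_{Jk}+O(e^{-\gamma k^3})$ on the circle $|x|=\ell_{Jk-1}$. Hence $\|u(t)\|_{L^\infty}\ge\gamma V_k$. This proves (i), (ii) and (iii).

\medskip\noindent
\textbf{Step 7: Proof of (iv).} Consider the times $t\in[t_k,t_{k+1})$ at which $\xi_{Jk}\le\Theta_k-k$. At these times, $m_n\le Ce^{-k}$ in block $k$, and \eqref{dormant} holds in all later blocks. So, for every $n\ge Jk$, both $\dot m_n/m_n$ and $u_1|_{\cR_n}$ equal $V_k(\beta_k+O(k^{-2}))$.

In a block $l<k$ we have $m_n\ge\gamma l^3$. By \eqref{profile}, \eqref{indb} and Lemma \ref{cycle}(c), on the annuli of that block,
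\[
u_1\le V_{l+1}(\beta_l+Cl^{-2})\le V_k(\beta_k+Ck^{-2}).
\]
The last inequality follows from \eqref{indb} if $l=k-1$, and from $A>1$ if $l\le k-2$. Outside all the annuli, $|u|\le C$. Therefore, at these times,
\[
\sup_{\R^2}u_1-\dot m_n/m_n\le CV_kk^{-2}+C\qquad\text{for }n\ge Jk .
\]
The rest of $[t_k,t_{k+1})$ has length at most $Ck^3/V_k$, and there both terms are $O(V_k)$.

The intervals with $k<k(n)$ thus contribute at most $C\sum_{k\le n}k^3+CT\le Cn^5$ to the integral in (iv). After the time $t_{k(n)}$, the integrand is $O(V_{k(n)})$ by (ii), and the remaining time is at most $Cn^5/V_{k(n)}$. This proves (iv). \qed

\section{Proof of Proposition \ref{averaging}}\label{s4}

All the conclusions of Proposition \ref{cascade} are available, and in particular $T\le Ck_0^5$. We write $X\lessapprox Y$ for $X\le e^{Cn^5}Y$. Such factors are negligible compared with any power of $\lambda_n$.

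\medskip\noindent
\textbf{Step 1: A weighted gradient bound.} Choose $r>2$ and $\theta>0$ such that
\[
\kappa:=\frac1{2\alpha}\Big(1+\frac2p-\frac2r\Big)<1,\qquad 2\alpha<\theta+\frac2p<2 .
\]
Put $X(t)=\|\min\{1,|x|\}^\theta\,\nabla u(t)\|_{L^r}$. We differentiate the formula
\[
v=e^{-\nu t\Lambda^{2\alpha}}v_0+\cS(j\times B-u\cdot\nabla u),
\]
and note that $\|\nabla v_0\|_{L^r}\le C$. By Proposition \ref{cascade}(ii) and (iii),
\[
\||x|^\theta(j\times B-f^r)\|_{L^p}\le\sum_ne^{Cn^2}h_n^{\theta+\frac2p-2\alpha}\le1 .
\]
Since $u$ is bounded in every $L^s(\D)$ with $s<\infty$, and is bounded outside $\D$,
\[
\||x|^\theta u\cdot\nabla u\|_{L^p(\D)}+\|u\cdot\nabla u\|_{L^r(\R^2\setminus\D)}\le CX .
\]
We apply \eqref{sw} to the two weighted terms, and Young's inequality to the outer term and to $f^r$. This gives
\[
X(t)\le C+C\int_0^t\big((t-s)^{-\kappa}+(t-s)^{-1/2\alpha}\big)(1+X(s))\,ds .
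\]
Hence $X\le Ce^{CT}$, and so
\begin{equation}\label{grad}
\|\nabla u\|_{L^r(|x|\ge\ell_n)}+\|u\|_{L^\infty(|x|\ge\ell_n)}\lessapprox1 .
\end{equation}

\medskip\noindent
\textbf{Step 2: The amplitudes.} Fix $n$ and drop it from $a,m,\lambda,\delta,g,b$. Call a function $\phi$ on $\Omega_n$ \emph{admissible} if, uniformly in time,
\[
\|\nabla^l\phi\|_{L^\infty}+\|\nabla^{l+1}\phi\|_{L^2}\lessapprox\delta^{-l}\qquad\text{for }l=0,1,2 .
\]
By Leibniz's rule, products of admissible functions are admissible. By \eqref{grad}, $u^n$ is admissible and $\|u-u^n\|_{L^2(\Omega_n)}\lessapprox\delta$. By Proposition \ref{cascade}(iii), $\zeta_n$, $e^{\zeta_n/2}$ and $m^{-1/2}a$ are admissible as well.

Next, $\partial_tu=-\nu\Lambda^{2\alpha}v+\mathbb P(j\times B-\dv(u\otimes v))$. By \eqref{energy} and the embedding $H^\alpha\subset L^4$, the time integrals of $\|\Lambda^\alpha v\|_{L^2}$, $\|j\times B\|_{L^1}$ and $\|u\otimes v\|_{L^2}$ are at most $k_0^C$. Hence
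\begin{equation}\label{dt}
\int_0^T\|\nabla^l\partial_tu^n\|_{L^2}\,dt\lessapprox\delta^{-1-l}\qquad\text{for }l=0,1 .
\end{equation}

\medskip\noindent
\textbf{Step 3: Approximate packets.} Put $\mathsf r=(g,b)\in\ker\mathsf A_1$, and
\[
\Xi=\tfrac12u_1^na\,\mathsf r+\partial_2a\,\mathsf A_2\mathsf r+a\,(u^n\times b,0).
\]
Let $\mathsf r'=(g',e_1\times g')$ with $g'\perp e_1$. Then
\[
\mathsf r\cdot\mathsf r'=2g\cdot g',\qquad \mathsf A_2\mathsf r\cdot\mathsf r'=0,\qquad (u^n\times b)\cdot g'=-u_1^n\,g\cdot g'.
\]
So $\Xi\perp\ker\mathsf A_1$, and there is a unique $G\perp\ker\mathsf A_1$ with $\mathsf A_1G=-\Xi$. Define
\[
\Pi_n=a\cos(\lambda x_1)\,\mathsf r,\qquad \tilde F_n=\Pi_n+\lambda^{-1}\sin(\lambda x_1)\,G .
\]
Since $\partial_ta=\frac12u_1^na$,
\begin{equation}\label{residual}
\cL\tilde F_n=\lambda^{-1}\sin(\lambda x_1)\,\cL G+a\cos(\lambda x_1)\big((u-u^n)\times b,0\big).
\end{equation}
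The components of $G$ are constant linear combinations of those of $au^n$ and $\partial_2a$. Step 2 therefore gives
\[
m^{-1/2}\|G\|_{L^\infty}\lessapprox\delta^{-1},\qquad m^{-1/2}\|\nabla^lG\|_{L^2}\lessapprox\delta^{-l}\quad\text{for }l\le2 .
\]
The components of $\partial_tG$ are combinations of those of $au_1^nu^n$, $\partial_2(au_1^n)$ and $a\partial_tu^n$. By \eqref{grad} and \eqref{dt}, we get $\int_0^Tm^{-1/2}\|\nabla^l\cL G\|_{L^2}\,dt\lessapprox\delta^{-1-l}$ for $l=0,1$. Since $\lambda=\delta^{-2}$, \eqref{residual} yields
\begin{equation}\label{res2}
\int_0^Tm^{-1/2}\|\nabla^l\cL\tilde F_n\|_{L^2}\,dt\lessapprox\delta^{1-2l}\qquad\text{for }l=0,1 .
\end{equation}

\medskip\noindent
\textbf{Step 4: The exact packets.} Let $F_n$ solve the linear problem $\cL F_n=0$, $F_n(0)=F_n^0$, with the given velocity $u$. Then $F=\sum_nF_n$. By Lemma \ref{maxwell} and \eqref{geometry}, $F_n$ is supported in $\{x_1\le-\ell_n\}$.

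Let $W$ be any smooth field with this support. Lemma \ref{maxwell} and Proposition \ref{cascade}(ii) and (iv) give
\begin{equation}\label{stab}
\sup_{t\le T}m^{-1/2}\|W\|_{L^2}\lessapprox m(0)^{-1/2}\|W(0)\|_{L^2}+\int_0^Tm^{-1/2}\|\cL W\|_{L^2}\,dt .
\end{equation}
Take $W=F_n-\tilde F_n$, and put $N_l=\sup_tm^{-1/2}\|\nabla^lW\|_{L^2}$. Initially, $m^{-1/2}\|\nabla^lW\|_{L^2}\lessapprox\lambda^{l-1}$ for $l=0,1$. So \eqref{res2} and \eqref{stab} give $N_0\lessapprox\delta$.

The commutator of $\nabla$ with $\cL$ is bounded pointwise by $|\nabla u||W|$. Applying \eqref{stab} to $\nabla W$, and using \eqref{grad} and the Gagliardo-Nirenberg inequality, we obtain
\[
N_1\lessapprox\delta^{-1}+N_0^{1-2/r}N_1^{2/r}.
\]
Since $r>2$, it follows that $N_1\lessapprox\delta^{-1}$. Hence $\|W\|_{L^{2p}}\lessapprox N_0^{1/p}N_1^{1-1/p}\lessapprox\delta^{2/p-1}$. As $p<2$ and $\lambda^{-1}\|G\|_{L^\infty}\lessapprox\delta$, we conclude that
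\begin{equation}\label{small}
\|F_n-\Pi_n\|_{L^{2p}}\le\lambda_n^{-\gamma}.
\end{equation}

\medskip\noindent
\textbf{Step 5: The Lorentz force.} The force is the quadratic expression $(E+v\times B)\times B$ in $F$. The fields $\Pi_n$ have disjoint supports. For $F=\Pi_n$ the force equals
\[
a_n^2\cos^2(\lambda_nx_1)\,(u\times b_n)\times b_n=-2\rho_n\cos^2(\lambda_nx_1)M_nu .
\]
Thus $f^r$ consists of the terms containing at least one factor $F_n-\Pi_n$. By \eqref{geometry}, this factor vanishes on the support of $\Pi_l$ for $l>n$. Moreover, $|v|\lessapprox1$ on its support, and $\sum_{l\le n}\|\Pi_l\|_{L^{2p}}\lessapprox1$. Hence \eqref{small} gives
\[
\|f^r\|_{L^p}\le\sum_ne^{Cn^5}\lambda_n^{-\gamma}\le e^{-k_0^5}.
\]
For $f^o$, put $\Phi_n=\rho_nM_nu$ and write
\[
2\lambda_n\cos(2\lambda_nx_1)\Phi_n=\partial_1\big(\sin(2\lambda_nx_1)\Phi_n\big)-\sin(2\lambda_nx_1)\partial_1\Phi_n .
\]
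We have $\|\Phi_n\|_{L^q}+\|\nabla\Phi_n\|_{L^2}\lessapprox1$ and $L^2\subset W^{-1,q}$. Therefore $\|f^o\|_{W^{-1,q}}\le e^{-k_0^5}$.

\medskip\noindent
\textbf{Step 6: The convective term.} The field $F$ is supported in $\{|x|\le1+2T\}$, and $\frac2{1+\alpha}<p$. Hence
\[
\|j\times B\|_{L^{2/(1+\alpha)}}\le C(1+T)^2\|f^r\|_{L^p}+\sum_ne^{Cn^2}h_n^{1-\alpha}\le e^{-\gamma k_0^4}.
\]
The difference $w=u-u^0$ vanishes at $t=0$. Since $\dot H^\alpha\subset L^{2/(1-\alpha)}$, its energy inequality reads
\[
\frac d{dt}\|w\|_{L^2}^2\le2\|\nabla u^0\|_{L^\infty}\|w\|_{L^2}^2+C\|j\times B\|_{L^{2/(1+\alpha)}}^2 .
\]
By \eqref{background}, $\|w\|_{L^2}\le e^{-\gamma k_0^4}$. Together with Proposition \ref{cascade}(ii), this gives $\|w\|_{L^{4q}}\le C$. By interpolation,
\[
\|H\|_{L^q}\le C\big(\|w\|_{L^q}+\|w\|_{L^{2q}}^2\big)\le e^{-\gamma k_0^4}.
\]
Combining this with Step 5, we obtain $\cN\le e^{-k_0}$. \qed

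\section{Appendix}\label{s5}

\subsection{Appendix A: The fractional Stokes kernel}

Scaling and a dyadic decomposition of the symbol give the standard bounds
\[
|\partial_t^i\nabla^lK_t(x)|\le C(t^{1/2\alpha}+|x|)^{-2-l-2\alpha i},\qquad \int_0^\infty|K_s(x)|\,ds\le C|x|^{2\alpha-2}.
\]
For $s\le1$, the norms of $K_s$ in $L^{p'}$ and $W^{1,q'}$ are $O(s^{-1/\alpha p})$ and $O(s^{-(1+2/q)/2\alpha})$. For $s\ge1$ they are bounded. H\"older increments cost a further factor $s^{-\eta/2\alpha}$. By our choice of exponents, if $f$ vanishes for $t<0$, then
\begin{equation}\label{holder}
\|\cS f\|_{C^\eta([0,T]\times\R^2)}\le C(1+T)\|f\|_{L^\infty(0,T;L^p+W^{-1,q})}.
\end{equation}
Now let $f$ be supported in $(-\infty,T]\times\D$. For $s\ge1$ we can use $\|K_s\|_{L^\infty}\le Cs^{-1/\alpha}$, which is integrable because $\alpha<1$. Uniformly in $T$ and $\tau_0\ge1$, we get
\begin{gather}
\|(1+|y|)^{2-2\alpha}\cS f\|_{L^\infty}+[\cS f]_\eta\le C\|f\|_{L^\infty},\label{unit}\\
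\|\cS f-\cG f\|_{L^\infty}\le C\sup_{0\le\tau\le\tau_0}\|f-f(\cdot-\tau)\|_{L^\infty}+C\tau_0^{1-1/\alpha}\|f\|_{L^\infty}.\label{quasi}
\end{gather}

Next let $0\le\tilde\varrho\le\varrho$. The $\varrho$-mass of any disk of radius $\delta$ is at most $C\delta^{2-\alpha}$. Splitting the convolution at distance $\delta$ gives
\[
|\cG(\tilde\varrho\phi)|\le C\delta^\alpha\|\phi\|_{L^\infty}+C\delta^{2\alpha-2}\|\phi\|_{L^2(\tilde\varrho)}.
\]
Optimizing in $\delta$, we obtain
\begin{equation}\label{interp}
\|\cG(\tilde\varrho\phi)\|_{L^\infty}\le C\|\phi\|_{L^\infty}^{1-\vartheta}\|\phi\|_{L^2(\tilde\varrho)}^\vartheta,\qquad\vartheta=\frac\alpha{2-\alpha}.
\end{equation}
By Schur's test, $\phi\mapsto\cG(\tilde\varrho\phi)$ is also bounded on $L^2(\tilde\varrho)$, uniformly in $\tilde\varrho$.

Finally, let $p<r<\infty$, $\iota=\frac2p-\frac2r$ and $-\frac2r<\theta<2-\frac2p$. The Stein-Weiss inequality \cite{SW} states that $\||x|^\theta(|x|^{\iota-2}*f)\|_{L^r}\le C\||x|^\theta f\|_{L^p}$. Since $|\nabla K_t|\le Ct^{-(1+\iota)/2\alpha}|x|^{\iota-2}$, it gives
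\begin{equation}\label{sw}
\||x|^\theta\,\nabla K_t*f\|_{L^r}\le Ct^{-(1+\iota)/2\alpha}\||x|^\theta f\|_{L^p}.
\end{equation}

\subsection{Appendix B: The Stokes system with a large damping}

\begin{lemma}\label{brinkman}
Let $\cM(t,y)$ be symmetric matrices supported in $[0,T]\times\D$, with $0\le\cM\le\mu$ and $\mu\ge1$. Let $d$ be bounded and satisfy $d+\cS(\cM d)=f$ on $(-\infty,T]\times\D$. Then $\|d\|_{L^\infty}\le C\mu^C\|f\|_{L^\infty}$, with $C$ independent of $T$.
\end{lemma}

\begin{proof}
For $\tau\ge1$, put
\[
N(\phi)^2=\sup_{t\le T}\frac1\tau\int_{-\infty}^te^{-(t-s)/\tau}\|\phi(s)\|^2_{L^2(\D)}\,ds .
\]
Split $\cS(\cM d)=z+z'$, where $z(t)=\int_0^\infty e^{-s/\tau}K_s*(\cM d)(t-s)\,ds$. On $L^2(\D)$, convolution with $K_s$ has norm at most $C(1+s)^{-1/\alpha}$. By Minkowski's inequality,
\[
N(z')\le C\mu N(d)\int_0^\infty\min\{1,s/\tau\}(1+s)^{-1/\alpha}\,ds\le C\mu\tau^{1-1/\alpha}N(d).
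\]
The field $z$ solves $\partial_tz+\tau^{-1}z+\nu\Lambda^{2\alpha}z=\mathbb P\cM(f-z'-z)$. Since $\cM\ge0$,
\[
\frac d{dt}\|z\|_{L^2}^2+\frac2\tau\|z\|_{L^2}^2+2\nu\|\Lambda^\alpha z\|_{L^2}^2\le\mu\|f-z'\|_{L^2(\D)}^2 .
\]
Multiply by $e^{t/\tau}$, integrate, and use $\|z\|_{L^2(\D)}\le C\|\Lambda^\alpha z\|_{L^2}$. This gives $N(z)\le C\mu^{1/2}N(f-z')$. Therefore
\[
N(d)\le C\mu^{1/2}N(f)+C\mu^{3/2}\tau^{1-1/\alpha}N(d).
\]
With $\tau=C\mu^{3\alpha/(2-2\alpha)}$ the last term is absorbed, and $N(d)\le C\mu^{1/2}\|f\|_{L^\infty}$.

Finally, split the time integral defining $\cS$ at $s_0\in(0,1)$. For $s\le s_0$ use $\|K_s(y-\cdot)\|_{L^1(\D)}\le Cs^{-1/2}$, and for $s\ge s_0$ use $\|K_s\|_{L^\infty}\le Cs^{-1/\alpha}$. We find
\[
\|d\|_{L^\infty}\le\|f\|_{L^\infty}+C\mu s_0^{1/2}\|d\|_{L^\infty}+C\mu s_0^{-2}\tau^{1/2}N(d).
\]
Choosing $s_0=\gamma\mu^{-2}$ completes the proof.
\end{proof}

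\subsection{Appendix C: The matrix $D$ and proof of Lemma \ref{cycle}}

The function $\varrho/\nu$ is M. Riesz's equilibrium density of the disk. Its potential $P=\nu^{-1}\Lambda^{-2\alpha}\varrho$ is the probability that the $2\alpha$-stable process hits $\D$. By \cite{La,BGR},
\[
P=1\ \text{ on }\D,\qquad P(s)=\frac{\sin\pi\alpha}\pi\int_{s^2-1}^\infty\frac{\tau^{\alpha-1}}{1+\tau}\,d\tau\quad\text{for }s=|y|>1 .
\]
Let $\bar P(s)$ be the average of $P$ over $s\D$. An integration by parts gives
\[
Q(s):=\bar P(s)-P(s)=\frac{\sin\pi\alpha}{\pi\alpha}\,\frac{(s^2-1)_+^\alpha}{s^2}.
\]
We have $\mathbb P(PU)=PU+(\nabla^2\Psi)U$, where $\Psi$ is radial and $-\Delta\Psi=P$. Here $\Psi'/s=-\bar P/2$ and $\Psi''=\bar P/2-P$. Thus, for $y=s(\cos\varphi,\sin\varphi)$,
\[
D(y)=\frac12\begin{pmatrix}P+Q\cos2\varphi&Q\sin2\varphi&0\\ Q\sin2\varphi&P-Q\cos2\varphi&0\\0&0&2P\end{pmatrix}.
\]
In particular $D=D_0$ on $\D$. The function $Q$ has a unique maximum $Q_*$, which is nondegenerate and is attained at $s^2=(1-\alpha)^{-1}$. Hence $-Q\sin2\varphi$ has exactly two maximum points $\pm Y_*$, both nondegenerate, where
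\[
Y_*=\frac{(1,-1)}{\sqrt{2(1-\alpha)}} .
\]
Note that $Y_{*,1}>1$ because $\alpha>\frac12$.

\begin{proof}[Proof of Lemma \ref{cycle}]
\textbf{Step 1: Two obstacles that amplify.} We identify $e_1^\perp$ with $\R^2$. Choose $1<s_1<s_2$ close to $1$, so that $Q/P$ takes two different values in $(0,1)$ at these radii. Let $\mathsf g_1=(1,-1)/\sqrt2$, and let $\mathsf g_2$ be a nearby unit vector.

At $y=(s_i,0)$ the matrix $D$ is diagonal. By \eqref{transfer}, $\cT_{\mathsf g_i}(m,(s_i,0))$ multiplies $U_1$ by
\[
1-\frac m{2+m}\bar P(s_i)\in[1-\bar P(s_i),1],
\]
where $\bar P(s_i)<1$. This will give (b). For $m=\infty$, the matrix acts on $e_1^\perp$ as
\[
S_i=I-d_i\otimes\mathsf g_i,\qquad d_i=\frac{\operatorname{diag}\big(\tfrac12(P-Q),\,P\big)(s_i)\,\mathsf g_i}{\mathsf g_i\cdot\operatorname{diag}(\tfrac12,1)\,\mathsf g_i}.
\]
All entries of $S_i$ are positive, and $0<\det S_i<1$. Moreover,
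\[
I-S_2S_1=\big(d_1-(\mathsf g_2\cdot d_1)d_2\big)\otimes\mathsf g_1+d_2\otimes\mathsf g_2,
\]
so that
\[
\det(I-S_2S_1)=\det(d_1,d_2)\det(\mathsf g_1,\mathsf g_2).
\]
By the choice of $s_1$ and $s_2$, $\det(d_1,d_2)\neq0$ when $\mathsf g_2=\mathsf g_1$. Rotating $\mathsf g_2$ slightly in the appropriate direction therefore makes $\det(I-S_2S_1)$ negative. Then $S_2S_1$ has eigenvalues $\mu>1>\mu'>0$.

By the Perron-Frobenius theorem, $\mu$ has right and left eigenvectors $z=(0,z_2,z_3)$ and $z^*=(0,z_2^*,z_3^*)$ with positive last two entries. We normalize them by $|z|=1$ and $z^*\cdot z=1$. As $\mathsf g_2\to\mathsf g_1$, both $z$ and $S_1z$ tend to $(0,1,1)/\sqrt2$, which is orthogonal to $e_1$ and $\mathsf g_1$. We can therefore fix $\mathsf g_2$ so that
\begin{equation}\label{quiet}
\sup_y|(\cT_{\mathsf g_1}(\infty,y)z)_1|+\sup_y|(\cT_{\mathsf g_2}(\infty,y)S_1z)_1|\le\tfrac12Q_*z_2 .
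\end{equation}
Let $\Sigma=\cT_{\mathsf g_2}(\infty,(s_2,0))\,\cT_{\mathsf g_1}(\infty,(s_1,0))$. Then
\begin{equation}\label{powers}
\Sigma^l=\mu^l\,z\otimes z^*+O(1)\qquad\text{uniformly in }l\ge0 .
\end{equation}

\textbf{Step 2: The last obstacle.} We take $J=2N+1$. The first $2N$ obstacles are $N$ copies of the pair just constructed. The last one has $g=e_2$ and a point $Y$ that remains to be chosen. Thus $\cB=\cT_{e_2}(\infty,Y)\Sigma^N$.

The vector $\cT_{e_2}(\infty,Y_*)z=(Q_*z_2,(1-P)z_2,z_3)$ has positive entries. The same holds with $Y_*$ replaced by any $Y$ in a small closed disk $\mathcal O\subset\{y_1>1\}$ centred at $Y_*$. By \eqref{powers}, for large $N$ and all $Y\in\mathcal O$, the matrix $\cB$ has a simple dominant eigenvalue $A\asymp\mu^N$. Its unit eigenvector $\bar U(Y)$ depends continuously on $Y$, and satisfies $\bar U_1\ge\gamma$ and $z^*\cdot\bar U\ge\gamma$. This gives (a), up to normalization.

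Put $W=\Sigma^N\bar U(Y)=\mu^N(z^*\cdot\bar U)z+O(1)$. The function
\[
y\mapsto(\cT_{e_2}(\infty,y)W)_1=(1-P-Q\cos2\varphi)W_1-Q\sin2\varphi\,W_2
\]
is even. After division by $W_2$, it is a small perturbation of $-Q\sin2\varphi$, uniformly on $\R^2$ and in $C^2(\mathcal O)$. For large $N$, it therefore attains its global maximum exactly at two points $\pm Y'$, where $Y'\in\mathcal O$ depends continuously on $Y$. By Brouwer's theorem we can choose $Y$ so that $Y'=Y$. The maximum is then
\[
A\bar U_1=\mu^N(z^*\cdot\bar U)Q_*z_2+O(1).
\]
This proves (c) for $i=J-1$. For $i<J-1$, \eqref{quiet} and \eqref{powers} bound the quantity in (c) by $\frac12\mu^N(z^*\cdot\bar U)Q_*z_2+O(1)$, which is smaller when $N$ is large. Dividing $\bar U$ by $\bar U_1$ finishes the proof.
\end{proof}

\subsection{Appendix D: An energy estimate for the Maxwell system}

\begin{lemma}\label{maxwell}
Let $u$ be smooth and bounded, and let $W$ be smooth with compact support in $x$.
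\begin{enumerate}
\item[(i)] If $\cL W=0$ and $W(0)$ is supported in $\{x_1\le s\}$, then so is $W(t)$ for $t\ge0$.
\item[(ii)] Assume $|u|\le C_0(1+|x|^{-1/4})$. There is a fixed norm $\|\cdot\|_\Phi$, equivalent to the $L^2$ norm, such that
\[
\frac d{dt}\|W\|_\Phi^2\le\Big(\sup_{\operatorname{supp}W}u_1+C\Big)\|W\|_\Phi^2+2\|W\|_\Phi\|\cL W\|_\Phi,
\]
where $C$ depends only on $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=(E,B)$ and $\mathfrak q=-\mathsf A_1W\cdot W=|E+e_1\times B|^2+B_1^2$. Then $0\le\mathfrak q\le2|W|^2$, and
\[
\partial_t|W|^2-\partial_1\mathfrak q+\partial_2(\mathsf A_2W\cdot W)=2u\cdot(E\times B)-2E\cdot(E+e_1\times B)+2W\cdot\cL W .
\]
Since $2E\times B=|W|^2e_1+O(\sqrt{\mathfrak q}\,|W|)$, the right-hand side is at most
\[
u_1|W|^2+C(1+|u|)\sqrt{\mathfrak q}\,|W|+2W\cdot\cL W .
\]
For (i), integrate against a bounded nondecreasing function of $x_1$ that vanishes exactly on $\{x_1\le s\}$, and apply Gronwall's inequality.

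For (ii), let $\Phi(x_1)$ be a primitive of $|x_1|^{-1/2}\mathbf 1_{|x_1|\le1}$, which is bounded. Put $\|W\|_\Phi^2=\int e^\Phi|W|^2\,dx$. The term $-\partial_1\mathfrak q$ contributes $\int\Phi'e^\Phi\mathfrak q\,dx$ to the left-hand side. This absorbs the error, because $C(1+|u|)\sqrt{\mathfrak q}\,|W|\le\Phi'\mathfrak q+C|W|^2$.
\end{proof}

\subsection{Appendix E: A continuation criterion}

\begin{lemma}\label{continuation}
If $T_*<\infty$, then $v\in L^\infty((0,T_*)\times\R^2)$ and $j\times B\in L^\infty(0,T_*;L^p)$ cannot both hold.
\end{lemma}

\begin{proof}
Suppose that both hold, and let $r>2$ be as in Section \ref{s4}. Duhamel's formula, Young's inequality and the singular Gronwall inequality give $\nabla v\in L^\infty_tL^r$. Next,
\[
\frac d{dt}\|\nabla F\|_{L^2}\le C\|\nabla F\|_{L^2}+C\|\nabla v\|_{L^r}\|F\|_{L^{2r/(r-2)}},
\]
so $F\in L^\infty_tH^1$. Hence $j\times B\in L^\infty_tL^q$. Since $1+\frac2q<2\alpha$, Duhamel's formula now gives $\nabla v\in L^\infty_{t,x}$.

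The standard product and commutator estimates then show that $E_3(t)=e+\|(v,F)\|_{H^3}^2$ satisfies
\[
\frac{d}{dt}E_3\le C(1+\|F\|_{L^\infty}^2)E_3 .
\]
By the Brezis-Gallouet inequality \cite{BG} and the $H^1$ bound, $\|F\|_{L^\infty}^2\le C\log E_3$. So $E_3$ stays bounded, which contradicts $T_*<\infty$.
\end{proof}

\end{document}
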